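# PIR and batch codes beyond the square-root barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Linear $k$-PIR codes of dimension $n$ need redundancy $\Omega(\sqrt n)$ once $k\ge3$. We show that this barrier is due to linearity. We construct binary systematic $n^\varepsilon$-PIR codes with redundancy at most $n^{\sqrt{2\varepsilon}+\varepsilon+o(1)}$, and $n^\varepsilon$-batch codes with redundancy at most $n^{\sqrt{2\varepsilon}+3\varepsilon+o(1)}$. In both models, the optimal redundancy is therefore $n^{o(1)}$ exactly when $k=n^{o(1)}$. We also improve the best bounds for linear codes. Our binary linear batch codes have a smaller exponent than was known for every $0<\varepsilon<1$, and our binary linear PIR codes improve the known exponent on most of $(1/4,1)$.

## 1. Introduction

Fix an encoder $\{0,1\}^n\to\{0,1\}^{n+r}$. Its *redundancy* is $r$. A *recovering set* for a message bit is a set of codeword positions whose contents determine that bit.

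- The code is a *$k$-PIR code* if every message bit has $k$ pairwise disjoint recovering sets [FVY].
- It is a *$k$-batch code* if every list of $k$ message bits, with repetitions allowed, has pairwise disjoint recovering sets [IKOS].

These definitions are used without a linearity assumption in [IKOS, HPPVY, HL, LW2]. Asi and Yaakobi [AY] work with linear codes. We treat both settings.

All our codes are binary and systematic. Let $r_P(n,k)$ and $r_B(n,k)$ be the least redundancies of such PIR and batch codes, and put
$$\delta_P(\varepsilon)=\limsup_{n\to\infty}\log_n r_P(n,\lceil n^\varepsilon\rceil),\qquad \delta_B(\varepsilon)=\limsup_{n\to\infty}\log_n r_B(n,\lceil n^\varepsilon\rceil).$$
The superscript "lin" restricts to linear codes. The redundancies are nondecreasing in $k$. They are also nondecreasing in $n$, by shortening (fixing message bits to zero and deleting them). A $k$-PIR code has distance at least $k$, so $r_B\ge r_P\ge k-1$.

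### 1.1 Previous results

The main theorems of [AY] for binary codes give
$$\delta_P^{\rm lin}(\varepsilon)\le 1-\frac{m-1-m\varepsilon}{2m(m-1)}\quad\Big(\varepsilon<1-\frac1m\Big),\qquad \delta_B^{\rm lin}(\varepsilon)\le\frac56+\frac\varepsilon3\quad\Big(\varepsilon<\frac12\Big).$$

Most later improvements use the lifted codes of Guo, Kopparty and Sudan [GKS]. They involve the constants $\gamma_m=m-\log_2\lambda_m$, where $\lambda_m$ is the largest eigenvalue of an explicit matrix given in [HPPV]. We have
$$\gamma_2=2-\log_23\approx0.41504,\qquad \gamma_3\approx0.14479,\qquad \gamma_4\approx0.04175,$$
and $0<\gamma_m\le-\log_2(1-2^{-m})$ in general [HPPVY]. To my knowledge, the best previous exponents are the following. All come from linear codes.

*Binary PIR codes:*

- **(P1)** $\frac12+\varepsilon$ [LC, AY].
- **(P2)** $\frac12+\varepsilon\log_2(2-2^{-d})$ at $\varepsilon=\frac1{2d}$, for integers $d\ge1$ (Hastings, Kanne, Li and Wootters [HKLW]).
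- **(P3)** $1-\frac1{2m}+\frac{1-2\gamma_m}{2m-2}\varepsilon$ for $\varepsilon\le1-\frac1m$ (Li and Wootters [LW1] for $m=2$; Holzbaur, Polyanskaya, Polyanskii, Vorobyev and Yaakobi [HPPVY] for all $m$).

*Binary batch codes:*

- **(B1)** $\frac12+\frac32\varepsilon$ (Polyanskii and Vorobyev [PV]).
- **(B2)** $1-\gamma_m(1-\frac1m-\varepsilon)$ for $1-\frac2m\le\varepsilon\le1-\frac1m$ ([PPV] for $m=2$; [HPPV] for all $m$).
- **(B3)** $1-\frac{m-2-m\varepsilon}{4m(m-1)}$ for $\varepsilon<1-\frac2m$ (journal version of [AY]).

For $k\ge3$, linear codes satisfy the lower bounds $r_P^{\rm lin}(n,k)=\Omega(\sqrt n)$ [RV, W] and $r_B^{\rm lin}(n,k)=\Omega(\sqrt{nk})$ [LW2]. Hollmann and Luhaäär [HL] suspected that nonlinear 3-PIR codes are never shorter than the best linear ones.

### 1.2 New results

**Theorem 1 (main theorem).** For $0<\varepsilon\le\frac12$, let
$$\Delta(\varepsilon)=\min_{t\in\mathbb Z,\ t\ge2}\Big(\frac{1-\varepsilon}{t}+\frac{(t+1)\varepsilon}{2}\Big).$$

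1. $\delta_P(\varepsilon)\le\Delta(\varepsilon)\le\sqrt{2\varepsilon}+\varepsilon$.
2. $\delta_B(\varepsilon)\le\Delta(\varepsilon)+2\varepsilon$.
3. For fixed $k$, both $r_P(n,k)$ and $r_B(n,k)$ are at most $\exp\big(O_k(\sqrt{\log n\log\log n})\big)$.
4. Each of $r_P(n,k)$ and $r_B(n,k)$ is at most $n^{o(1)}$ if and only if $k\le n^{o(1)}$.

All previous exponents were at least $1/2$, whereas these tend to $0$ with $\varepsilon$. The PIR codes are polynomially better than *every* linear code when $\varepsilon<1/9$ (take $t=4$). The batch codes are polynomially better than every systematic linear code when $\varepsilon<3/43$ (take $t=5$). Part 3 refutes the suggestion in [HL].

The next two theorems improve the bounds in the linear setting of [AY].

**Theorem 2.** For every integer $m\ge2$ and every $\varepsilon>0$ with $\frac{m-2}{2m-1}\le\varepsilon\le1-\frac1m$,
$$\delta_P^{\rm lin}(\varepsilon)\le 1-\frac{(m-1-m\varepsilon)+\gamma_m\big((2m-1)\varepsilon-m+2\big)}{m^2-m+1}.$$

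**Theorem 3.**

1. For $k\le\sqrt n$, we have $r_B^{\rm lin}(n,k)=O(k\sqrt n\log^{10}n)$.
2. Let $\eta>0$. If $\delta_P^{\rm lin}(\varepsilon)\le1-\eta$, then $\delta_B^{\rm lin}\big(\frac{\varepsilon}{1+2\eta}\big)\le1-\frac{\eta}{1+2\eta}$. If $\delta_P(\varepsilon)\le1-\eta$, then $\delta_B\big(\frac{\varepsilon}{1+\eta}\big)\le1-\frac{\eta}{1+\eta}$.
3. For $m\ge3$ and $0<\varepsilon<1-\frac1m$,
$$\delta_B^{\rm lin}(\varepsilon)\le1-\min\Big\{\frac{m-1-m\varepsilon}{m^2+m-1},\ \frac1{2m+1}\Big\}.$$

### 1.3 Comparison

**The linear batch exponent improves at every $\varepsilon\in(0,1)$.** For $\varepsilon<\frac12$, Theorem 3(1) gives the exponent $\frac12+\varepsilon$. This beats (B1) and the case $m=2$ of (B2). For $m\ge3$, Theorem 3(3) beats (B2), because $\gamma_m\le2^{1-m}<\frac{m}{m^2+m-1}$. It also beats (B3), because $m^2+m-1<4m(m-1)$ and the quantity subtracted in (B3) is less than $\frac1{4m}$.

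**The PIR exponent improves on $(0,0.22]\cup[0.27,\frac12)\cup[0.59,\frac23)\cup[0.68,1)$.** This comparison allows the earlier codes to be shortened. Theorem 1 gives the first interval. Theorem 2 gives the others with linear codes: its bound is strictly below (P3) for the same $m$, except at $\varepsilon=1-\frac1m$. I claim no PIR improvement in the three remaining gaps.

As $\varepsilon\to1$, taking $m\approx2/(1-\varepsilon)$ gives the exponent $1-(\frac14-o(1))(1-\varepsilon)^2$ for both linear problems. The previous constants were $\frac18$ for PIR codes and $\frac1{32}$ for batch codes.

The following exponents are rounded to three decimals.

| $\varepsilon$ | PIR, previous | PIR, new | Batch, previous | Batch, new (linear) | Batch, new (general) |
|---|---|---|---|---|---|
| 0.01 | 0.510 | 0.146 | 0.515 | 0.510 | 0.166 |
| 0.1 | 0.598 | 0.475 | 0.650 | 0.600 | 0.600 |
| 0.2 | 0.700 | 0.667 | 0.800 | 0.700 | 0.700 |
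| 0.4 | 0.784 | 0.767 (linear) | 0.958 | 0.900 | 0.825 |
| 0.6 | 0.940 | 0.930 (linear) | 0.990 | 0.954 | 0.945 |
| 0.75 | 0.990 | 0.982 (linear) | 0.998 | 0.986 | 0.984 |

Throughout the proofs, $n$ is sufficiently large and $[h]=\{1,\dots,h\}$.

## 2. Sketches modulo different primes

We use the Frankl–Wilson matrices [FW]. Playing different characteristics against each other is an idea of Alon [A], used with many primes in [AL]. Lubetzky and Stav [LS] applied it to nonlinear index coding. The sketches below are the minrank index codes of [BBJK].

**Lemma 4.** Fix a finite set of *colours*, and distinct primes $p_c$, one for each colour $c$. For every set $X$ with $|X|\le n$ there are integer matrices $A_c\in\mathbb Z^{X\times X}$ such that:

1. $A_c(x,x)=\pm1$ for all $x$.
2. If $x\ne y$, then $A_c(x,y)\not\equiv0\pmod{p_c}$ for at most one colour $c$.
3. The rank of $A_c$ modulo $p_c$ is at most $\exp\big(O(\sqrt{\log n\log\log n})\big)$, where the constant depends only on the primes.

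*Proof.* Let $h$ be least with $h^h\ge n$, so that $h=O(\log n/\log\log n)$. Embed $X$ in $[h]^h$, and let $d(x,y)\le h$ be the Hamming distance. Let $Q_c$ be the least power of $p_c$ exceeding $\sqrt h$. Put
$$A_c(x,y)=\binom{d(x,y)-1}{Q_c-1},$$
where the binomial coefficient is read as a polynomial in $d(x,y)$. At distance $0$ its value is $(-1)^{Q_c-1}$. This gives (1).

For $d(x,y)\ge1$, Lucas's theorem shows that the entry is nonzero modulo $p_c$ exactly when $Q_c$ divides $d(x,y)$. For $c\ne c'$, the numbers $Q_c$ and $Q_{c'}$ are coprime and their product exceeds $h$. This gives (2).

Each row is a rational polynomial of degree less than $Q_c$ in the $h^2$ indicator functions $\mathbf 1[y_i=v]$. So the rank over $\mathbb Q$, and hence the rank modulo $p_c$, is at most $(h^2+1)^{Q_c}$. Since $Q_c\le p_c\sqrt h$, this gives (3). ∎

Let $t$ be fixed, and let $X=X_1\times\dots\times X_t$ with every $|X_i|\le n$. Apply Lemma 4 to each $X_i$, with the same colours and primes, to obtain matrices $A^{(i)}_c$. For $0\le j<t$, write $X_{>j}=X_{j+1}\times\dots\times X_t$ and
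$$A_c^{>j}=A_c^{(j+1)}\otimes\dots\otimes A_c^{(t)}.$$
For $w\in X_{>j}$, define
$$N_c(w)=\{w'\in X_{>j}\setminus\{w\}:\ A_c^{>j}(w,w')\not\equiv0\pmod{p_c}\}.$$

Fix a basis of the row space of $A_c^{>j}$ over $\mathbb F_{p_c}$. The *$c$-sketch* of a table $g:X_{>j}\to\{0,1\}$ is the list of its inner products modulo $p_c$ with these basis vectors, written in binary. Rank is multiplicative under tensor products, so a sketch has $\exp(O(\sqrt{\log n\log\log n}))=n^{o(1)}$ bits.

**Lemma 5.**

1. The bit $g(w)$ is determined by the $c$-sketch of $g$ and the restriction of $g$ to $N_c(w)$.
2. Let $x,y\in X$. If $y_{>j}\in N_c(x_{>j})$ and $y_{>j'}\in N_{c'}(x_{>j'})$, then $c=c'$.

*Proof.* (1) The sketch determines $\sum_{w'}A_c^{>j}(w,w')g(w')$ modulo $p_c$. Subtracting the terms with $w'\in N_c(w)$ leaves $A_c^{>j}(w,w)g(w)$, and $A_c^{>j}(w,w)=\pm1$.

(2) Suppose $j\le j'$. Since $y_{>j'}\ne x_{>j'}$, some $i>j'$ has $x_i\ne y_i$. Both tensor products have a factor at coordinate $i$. Hence $A^{(i)}_c(x_i,y_i)\not\equiv0\pmod{p_c}$ and $A^{(i)}_{c'}(x_i,y_i)\not\equiv0\pmod{p_{c'}}$. Now apply Lemma 4(2). ∎

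**Proof of Theorem 1(3) for PIR codes.** Take $t=1$, $j=0$ and $k$ colours. Store the message $f:X\to\{0,1\}$ and its $k$ sketches. The $c$-th recovering set for $f(x)$ consists of the $c$-sketch and the message positions $N_c(x)$. By Lemma 5 these are recovering sets and they are disjoint. ∎

## 3. Polynomially many recovering sets from boundedly many primes

Using one prime per recovering set is useless once $k$ exceeds $\log n$, because the rank bound in Lemma 4 becomes trivial. Instead, each of $k$ users will write the requested bit as a sum of auxiliary bits. We arrange that only boundedly many users need any one slice $\{y:y_j=z\}$ of the message. Boundedly many colours then separate all the users.

**Proof of Theorem 1(1).**

*Parameters.* Put $\Delta_t=\frac{1-\varepsilon}t+\frac{(t+1)\varepsilon}2$. The choice $t=\lceil\sqrt{2/\varepsilon}\,\rceil$ shows that $\Delta(\varepsilon)\le\sqrt{2\varepsilon}+\varepsilon$.

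Now let $t\ge2$ attain the minimum, and put $\delta=\Delta_t$. Since $\Delta_2\le\Delta_1=1$, we have $\delta\le1$ and $\Delta_t\le\Delta_{t-1}$. The last inequality rearranges to $\delta\ge t\varepsilon$. Choose sets with
$$|X_1|=\lceil n^\delta\rceil,\qquad |X_j|=\lceil n^{\delta-j\varepsilon}\rceil\quad(2\le j\le t).$$
These exponents are nonnegative, and their sum is $t\delta-\big(\frac{t(t+1)}2-1\big)\varepsilon=1$. So $X=\prod_jX_j$ has at least $n$ elements, and it suffices to encode a message $f:X\to\{0,1\}$.

Let $K$ be the least power of two with $K\ge n^\varepsilon$, and let $L=\lceil1/\varepsilon\rceil$. Since $K^L\ge n$, we may identify each $X_j$ with a set of polynomials over $\mathbb F_K$ of degree less than $L$. The colours are the pairs in $[t-1]\times[L]$. Their number depends only on $\varepsilon$.

*Encoding.* For $j\in[t]$, $a\in\mathbb F_K$, $b\in\mathbb F_K^{j-1}$ and $z\in X_j$, define a table on $X_{>j}$ by
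$$F_{j,a,b,z}(w)=\bigoplus_{\substack{y\in X:\ y_j=z,\ y_{>j}=w,\\ y_i(a)=b_i\text{ for all }i<j}}f(y).$$
For $j=t$ the table is a single bit. For $j=1$ it is $w\mapsto f(z,w)$. This does not depend on $a$, and we regard it as one table for each $z$.

The codeword consists of:

- the message $f$;
- all the bits $F_{t,a,b,z}$;
- for each $j<t$ and $e\in[L]$, the $(j,e)$-sketch of every table $F_{j,a,b,z}$.

There are $|X_1|=O(n^\delta)$ tables with $j=1$. For each $j\ge2$ there are $K^j|X_j|=O(n^\delta)$ tables. The redundancy is therefore at most $n^{\delta+o(1)}$.

*Decoding.* Fix $x\in X$. We describe one recovering set for each *user* $a\in\mathbb F_K$. Put
$$b^{(j)}=(x_1(a),\dots,x_{j-1}(a)),\qquad T_j=F_{j,a,b^{(j)},x_j}(x_{>j}).$$
Then $T_1=f(x)$, and $T_t$ is a stored bit. Splitting the sum that defines $T_{j+1}$ according to the value of $y_j$ gives
$$T_{j+1}=T_j\oplus\bigoplus_{\substack{z\in X_j\setminus\{x_j\}\\ z(a)=x_j(a)}}F_{j,a,b^{(j)},z}(x_{>j}).$$
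Summing over $j$, we obtain
$$f(x)=T_t\oplus\bigoplus_{j=1}^{t-1}\ \bigoplus_{\substack{z\in X_j\setminus\{x_j\}\\ z(a)=x_j(a)}}F_{j,a,b^{(j)},z}(x_{>j}).\tag{1}$$

For $j<t$ and $z\in X_j\setminus\{x_j\}$, let
$$U_{j,z}=\{a\in\mathbb F_K: z(a)=x_j(a)\}.$$
This is the set of roots of a nonzero polynomial of degree less than $L$. So we may fix an injection $e_{j,z}:U_{j,z}\to[L]$.

User $a$ reads its bit $T_t$. For each pair $(j,z)$ with $a\in U_{j,z}$, it sets $c=(j,e_{j,z}(a))$ and also reads:

- the $c$-sketch of $F_{j,a,b^{(j)},z}$;
- all message bits $f(y)$ with $y_j=z$ and $y_{>j}\in N_c(x_{>j})$.

These message bits determine the table $F_{j,a,b^{(j)},z}$ on $N_c(x_{>j})$. By Lemma 5(1), the user learns the value of the table at $x_{>j}$. It therefore knows every term on the right of (1), and recovers $f(x)$.

*Disjointness.* We check that each codeword position is read by at most one user.

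- A stored bit $F_{t,a,b,z}$ can be read only by user $a$.
- The $(j,e)$-sketch of a table with last index $z$ can be read only by the user $e_{j,z}^{-1}(e)$.
- Suppose a message bit $f(y)$ is read using colour $c=(j,e)$. Then $y_{>j}\in N_c(x_{>j})$, so by Lemma 5(2) the pair $(x,y)$ determines $c$. Hence it determines $j$, $e$ and $z=y_j$. The reader must be $e_{j,z}^{-1}(e)$.

This gives $K\ge\lceil n^\varepsilon\rceil$ disjoint recovering sets. ∎

## 4. Batch codes by separating the requests

The next lemma uses two-level hashing, in the spirit of [FKS].

**Lemma 6.** For $k\le n$, we have $r_B(n,k)\le O(k^2\log^4n)\cdot r_P(n,k)$.

*Proof.* Let $\ell=\lceil\log_2n\rceil+1$. For large $n$ we have $\ell!\ge n^3$.

Fix a nonempty $T\subseteq[n]$ with $|T|\le k$. A random map $h:[n]\to[k]$ puts $\ell$ points of $T$ in one fibre with probability at most $k\binom k\ell k^{-\ell}\le n^{-2}$. There are at most $n^k$ sets $T$. Taking $k$ independent maps, we obtain a family $\mathcal H$ such that, for every $T$, some $h\in\mathcal H$ has fewer than $\ell$ points of $T$ in each fibre.

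A random map $g:[n]\to[\ell^2]$ is injective on a given set of size at most $\ell$ with probability at least $\frac12$. Since $n^\ell2^{-\ell^2}<1$, some family $\mathcal G$ of $\ell^2$ maps contains, for every such set, a map injective on it.

Consider the $k^2\ell^4$ indexed *blocks* $h^{-1}(i)\cap g^{-1}(j)$, where $h\in\mathcal H$, $g\in\mathcal G$, $i\in[k]$ and $j\in[\ell^2]$. Store the message once. For each block, store the redundant bits of a systematic $k$-PIR encoding of the message bits in that block.

Given $k$ requests, let $T$ be the set of requested indices. Choose a suitable $h\in\mathcal H$. For each $i$, choose $g_i\in\mathcal G$ injective on $T\cap h^{-1}(i)$. The blocks $h^{-1}(i)\cap g_i^{-1}(j)$ partition $[n]$, and each contains at most one element of $T$. Serve all requests for that element from the PIR code of its block. ∎

Lemma 6 gives Theorem 1(2) and the batch half of Theorem 1(3). If $k\le n^{o(1)}$, then parts 1 and 2 apply for every fixed $\varepsilon>0$ by monotonicity, so both redundancies are at most $n^{o(1)}$. The converse follows from $r_B\ge r_P\ge k-1$. This completes the proof of Theorem 1.

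## 5. Linear PIR codes

As in multiplicity codes [KSY] and their lifts [LW1, HPPVY], we store several field elements at each point of $\mathbb F_q^m$ and decode along lines. We make two changes:

- A point stores a polynomial in the *direction* of the line. This takes $s^{m-1}$ field elements, in place of about $s^m$ derivatives.
- A single field element is recovered from $O(s)$ lines, in place of $s^{m-1}$ lines.

We use one published count. Write $\nu\le_2g$ if, in every coordinate, each binary digit of $\nu$ is at most the corresponding digit of $g$.

**Fact 7** ([HPPV, Corollary 1]). Fix $m\ge2$ and $c\in[m]$, and let $u\ge m$ be a power of two. The number of $g\in\{0,\dots,u-1\}^m$ for which some $\nu\le_2g$ has $\sum_j\nu_j\equiv-c\pmod u$ is $O_m(u^{m-\gamma_m})$.

**The code.** Let $d=m-1$. Let $s$ and $u\ge2m$ be powers of two, and put $q=su$. Let $V$ be the space of polynomials over $\mathbb F_q$ in $d$ variables with all individual degrees less than $s$. Fix $A\subseteq\mathbb F_q$ of size $s$. Evaluation on $A^d$ identifies $V$ with $\mathbb F_q^{s^d}$.

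A *word* $F$ assigns a polynomial $F_P\in V$ to each point $P\in\mathbb F_q\times\mathbb F_q^d$. Its symbols are the values $F_P(a)$ for $a\in A^d$, so its length is $q^ms^d=u^ms^{2m-1}$. Define
$$(\Phi F)(a,b)=\sum_{\tau\in\mathbb F_q}F_{(\tau,\,b+\tau a)}(a)\qquad(a,b\in\mathbb F_q^d),$$
and let $\mathcal C=\ker\Phi$.

**Lemma 8.** Every symbol of $\mathcal C$ has at least $u^{m-1}s^{m-2}/(2d)$ disjoint recovering sets.

*Proof.* Consider the symbol $F_P(a_0)$. For each $a\in\mathbb F_q^d$, the equation $\Phi F=0$ determines $F_P(a)$ from the symbols at the other points of the line $P+\mathbb F_q\cdot(1,a)$. Lines with different $a$ meet only in $P$.

There are at least $q^{d-1}$ lines through $a_0$ in $\mathbb F_q^d$. On each of them choose $\lfloor(q-1)/(ds)\rfloor\ge q/(2ds)$ disjoint sets, each consisting of $ds$ points other than $a_0$. The total degree of $F_P$ is less than $ds$, so its values on any one of these sets determine $F_P(a_0)$.

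We have found at least $q^d/(2ds)=u^{m-1}s^{m-2}/(2d)$ disjoint sets of directions. They give disjoint recovering sets. ∎

**Lemma 9.** The rank of $\Phi$ is $O_m(s^{2m-2}u^{m-\gamma_m})$.

*Proof.* The space of words is spanned by the monomial words
$$F_{(\tau,y)}(a)=a_1^{e_1}\cdots a_d^{e_d}\,\tau^{i_0}y_1^{i_1}\cdots y_d^{i_d},\qquad 0\le e_j<s,\quad 0\le i_j<q.$$
Write $i_j=i_j'+sg_j$ with $0\le i'_j<s$ and $0\le g_j<u$. Since $s$ is a power of the characteristic, $F_{(\tau,b+\tau a)}(a)=G(\tau)H_g(\tau^s)$, where
$$G(Z)=Z^{i_0'}\prod_{j=1}^d a_j^{e_j}(b_j+Za_j)^{i_j'},\qquad H_g(Z)=Z^{g_0}\prod_{j=1}^d(b_j^s+Za_j^s)^{g_j}.$$
Let $G_w$ be the coefficient of $Z^w$ in $G$, and $H_{g,v}$ the coefficient of $Z^v$ in $H_g$. Both are polynomials in $(a,b)$.

Every $G_w$ lies in the space $\mathcal W$ of polynomials with degree less than $2s$ in each $a_j$ and less than $s$ in each $b_j$. This space has dimension $(2s^2)^d$.

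The sum $\sum_{\tau\in\mathbb F_q}\tau^i$ equals $1$ when $i$ is a positive multiple of $q-1$, and equals $0$ otherwise. The polynomial $G(Z)H_g(Z^s)$ has degree at most $m(q-1)$. Hence
$$\Phi F=\sum_{h=1}^m\ \sum_{w+sv=h(q-1)}G_wH_{g,v}.$$

In a nonzero term we have $0\le w\le m(s-1)$. Thus $s(hu-v)=w+h$ lies between $1$ and $ms$, and so $v=hu-c$ for some $c\in[m]$. The image of $\Phi$ is therefore contained in the sum of the function spaces
$$\mathcal W\cdot H_{g,\,hu-c}\qquad\big(g\in\{0,\dots,u-1\}^m,\ \ h,c\in[m]\big).$$

By Lucas's theorem, $H_{g,hu-c}\ne0$ requires some $\nu\le_2g$ with $\sum_j\nu_j=hu-c$. By Fact 7, only $O_m(u^{m-\gamma_m})$ of these spaces are nonzero. Each has dimension at most $(2s^2)^{m-1}$. ∎

**Proof of Theorem 2.** Put
$$\sigma=\frac{m-1-m\varepsilon}{m^2-m+1},\qquad\alpha=\frac{(2m-1)\varepsilon-m+2}{m^2-m+1}.$$
Both are nonnegative, and
$$m\alpha+(2m-1)\sigma=1,\qquad(m-1)\alpha+(m-2)\sigma=\varepsilon.$$
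Choose powers of two $s\in[n^\sigma,2n^\sigma)$ and $u\in[Cn^\alpha,2Cn^\alpha)$, where $C=C(m)$ is a large constant.

The length of $\mathcal C$ is at least $C^mn$ and is $O_m(n)$. By Lemma 9, its redundancy is an $O_m(s^{-1}u^{-\gamma_m})$ fraction of its length. For large $C$ the dimension is therefore at least $n$, and Lemma 8 gives at least $\lceil n^\varepsilon\rceil$ disjoint recovering sets per symbol.

Encode systematically on an information set, and expand each symbol in a basis of $\mathbb F_q$ over $\mathbb F_2$. Disjoint recovering sets remain disjoint. The resulting binary linear code has redundancy $O(n^{1-\sigma-\gamma_m\alpha}\log n)$, as claimed. ∎

## 6. Linear batch codes with redundancy $\tilde O(k\sqrt n)$

We start from parity checks along lines in a plane, as in the array construction of [AY]. Lines serving different requests are allowed to cross. A second layer of short checks supplies the bits at the crossings.

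**Proof of Theorem 3(1).**

*Notation.* Let $K$ and $q$ be the least powers of two with $K\ge2k$ and $q\ge2\sqrt n$. Then $K\le q$. Put
$$N=q^2,\qquad b=q/K,\qquad\ell=\log_2N,\qquad D=6\ell^2,\qquad E=500\ell^7.$$
The message is a function $f:\mathbb F_q^2\to\mathbb F_2$. Fix $K$ slopes. For one of these slopes $a$, let $R_{x,a}$ be the line through $x$ with slope $a$, with $x$ removed. Define
$$\Sigma_x=\bigcup_aR_{x,a},\qquad I_{x,x'}=\bigcup_{a\ne a'}(R_{x,a}\cap R_{x',a'}).$$
Then $|\Sigma_x|\le Kq=N/b$, $|I_{x,x'}|\le K^2$ and $I_{x,x'}\subseteq\Sigma_x$.

*Step 1: cells.* Take independent uniformly random partitions $\Pi_1,\dots,\Pi_D$ of the plane, each into $Kq$ labelled *cells* of size $b$. Cells of different partitions are regarded as distinct. Let $\Gamma_j(Y)$ be the union of the cells of $\Pi_j$ that meet $Y$.

With positive probability, every cell $S$, say $S\in\Pi_g$, has the following properties.

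- **(C1)** $|S\cap\Sigma_x|\le\ell$ for every $x$.
- **(C2)** $|S\cap S'|\le\ell$ for every cell $S'$ of another partition.
- **(C3)** $|S\cap\Gamma_j(I_{x,x'})|\le\ell$ for all $x,x'$ and all $j\ne g$.

Indeed, in each case $S$ is intersected with a set that is independent of $\Pi_g$ and has size at most $N/b$. So each condition fails with probability at most $\binom b\ell b^{-\ell}\le1/\ell!=N^{-\omega(1)}$. There are $N^{O(1)}$ conditions. Fix partitions satisfying all of them.

*Step 2: encoding.* Store $f$, and store the parity of $f$ on each of the $Kq$ lines with one of the fixed slopes. Assign distinct elements $\xi_y\in\mathbb F_N$ to the points $y$ of the plane. For each cell $S$, store in binary the checks
$$\sum_{y\in S}f(y)\,\xi_y^{\,i}\qquad(0\le i<E).$$
By the Vandermonde determinant, any set of at most $E$ bits of $S$ can be recovered from these checks and the other bits of $S$. The code is linear over $\mathbb F_2$. Its redundancy is $Kq(1+DE\ell)=O(k\sqrt n\log^{10}n)$.

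*Step 3: choosing lines.* Let $x_1,\dots,x_k$ be the requested points. Choose distinct slopes $a_1,\dots,a_k$ uniformly at random. Put $R_i=R_{x_i,a_i}$, and let $Y$ be the set of points lying in at least two of the $R_i$. We claim that, with positive probability, every cell $S\in\Pi_g$ satisfies
$$\sum_i|R_i\cap S|\le6\ell^2,\tag{2}$$
$$|Y\cap\Gamma_j(S)|\le72\ell^4\quad\text{for all }j\ne g.\tag{3}$$

Call a pair $(i,a)$ an *option*, and call it *chosen* if $a_i=a$. Since $K\ge2k$, any $h$ distinct options are all chosen with probability at most $k^{-h}$. Let $\mu\ge\ell$ be an integer. By a union bound, each of the following events has probability at most $\mu^{6\mu}/(6\mu)!\le(e/6)^{6\mu}\le N^{-6}$:

- **(E1)** A given family of at most $\mu k$ options contains $6\mu$ chosen options.
- **(E2)** A given graph on the options, with at most $\mu k^2$ edges, has a matching of size $6\mu$ whose vertices are all chosen.

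For fixed $x$, the sets $R_{x,a}$ are disjoint. So by (C1), at most $k\ell$ options $(i,a)$ have $R_{x_i,a}$ meeting $S$, and each such set meets $S$ in at most $\ell$ points. Hence (2) holds unless (E1) occurs with $\mu=\ell$.

For (3), fix $S$ and $j$. Join $(i,a)$ to $(i',a')$ if $i\ne i'$, $a\ne a'$, and $R_{x_i,a}$ meets $R_{x_{i'},a'}$ in a point of $\Gamma_j(S)$.

Fix $i\neq i'$ and put $I=I_{x_i,x_{i'}}$. By (C3), at most $\ell$ cells of $\Pi_j$ meet both $S$ and $I$. By (C1), each of them contains at most $\ell$ points of $I$. A point of $I$ determines both slopes. So at most $\ell^2$ edges join options of $i$ to options of $i'$.

The graph therefore has maximum degree at most $k\ell^2$ and at most $k^2\ell^2$ edges. Apply (E1) to every neighbourhood, and (E2) to the graph, with $\mu=\ell^2$. If none of these events occurs, the subgraph induced on the chosen options has maximum degree and matching number at most $6\ell^2$. The vertices of a maximal matching cover all its edges, so it has at most $12\ell^2\cdot6\ell^2=72\ell^4$ edges. Every point of $Y\cap\Gamma_j(S)$ is the unique crossing point of one of these edges. This gives (3).

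We have used $O(D^2N^2)$ events, each of probability at most $N^{-6}$. The claim follows. Fix slopes satisfying (2) and (3).

*Step 4: resolving the crossings.* A *demand* is a pair $(i,y)$ with $y\in R_i\cap Y$. Join it to the $D$ cells containing $y$. By (2), each cell is joined to at most $D$ demands. Hall's theorem therefore assigns distinct cells to the demands, each containing the point of its demand. Call these cells *active*.

A point of an active cell $S$ is *blocked* if it lies in some $R_i$ or in another active cell. Every active cell contains a point of $Y$. So by (3), each other partition has at most $72\ell^4$ active cells meeting $S$. By (2) and (C2), the number of blocked points of $S$ is at most
$$6\ell^2+D\cdot72\ell^4\cdot\ell\le E.$$
Thus the checks of $S$ and its unblocked bits determine $f$ on all of $S$.

Request $i$ reads:

- the stored parity of its line;
- the message bits in $R_i\setminus Y$;
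- for each demand $(i,y)$, the checks and the unblocked bits of the assigned cell.

It learns $f$ on all of $R_i$, and hence learns $f(x_i)$.

Different requests use different lines and different cells. The sets $R_i\setminus Y$ are disjoint. An unblocked point lies in no $R_i$ and in only one active cell. So the $k$ recovering sets are disjoint. ∎

## 7. Transferring PIR bounds to batch codes

The following product construction adapts the use of smooth decoding and composition in [IKOS].

**Lemma 10.** Let $M'=M+r_P(M,k)$ and $L=\lceil\log_2M'\rceil+2$. Then, for every positive integer $H$,
$$r_B(HM,k)\le H\,r_P(M,k)+M'\,r_B(H,L).$$
The same holds with all codes linear.

*Proof.* Arrange the message in $H$ rows of length $M$. Encode each row with a $k$-PIR code. Then encode each of the resulting $M'$ columns with an $L$-batch code. The result is systematic and has the stated redundancy.

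Each of the $k$ requests independently picks a uniformly random one of the $k$ disjoint recovering sets in its row. A request needs at most one bit from a given column, and it needs one with probability at most $1/k$. So a given column is needed by at least $L$ requests with probability at most $\binom kLk^{-L}\le1/L!<1/M'$.

For some choice of recovering sets, therefore, every column is needed by fewer than $L$ requests. The column codes supply all the needed bits from disjoint sets of positions. ∎

**Proof of Theorem 3(2).** Put $\theta=2$ in the linear case and $\theta=1$ in the general case. Take
$$M=\lceil n^{1/(1+\theta\eta)}\rceil,\qquad H=\lceil n/M\rceil=M^{\theta\eta+o(1)},\qquad k=\lceil M^\varepsilon\rceil.$$
The row code has redundancy at most $M^{1-\eta+o(1)}$. Hence $M'=O(M)$ and $L=O(\log H)$.

In the linear case, Theorem 3(1) gives a column code of redundancy at most $H^{1/2+o(1)}$. In the general case, Theorem 1(4) gives one of redundancy at most $H^{o(1)}$. In both cases this is $M^{(\theta-1)\eta+o(1)}$. Lemma 10 now gives total redundancy at most
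$$M^{1+(\theta-1)\eta+o(1)}=n^{1-\eta/(1+\theta\eta)+o(1)},$$
and $k\ge\lceil n^{\varepsilon/(1+\theta\eta)}\rceil$. ∎

**Proof of Theorem 3(3).** For $\frac{m-2}{2m-1}\le\varepsilon_0<1-\frac1m$, Theorem 2 gives $\delta_P^{\rm lin}(\varepsilon_0)\le1-\eta$ with $\eta=\frac{m-1-m\varepsilon_0}{m^2-m+1}$. Put $\varepsilon=\frac{\varepsilon_0}{1+2\eta}$ and $\eta'=\frac\eta{1+2\eta}$. By part 2, $\delta_B^{\rm lin}(\varepsilon)\le1-\eta'$.

Dividing the definition of $\eta$ by $1+2\eta$ gives
$$(m^2-m+1)\eta'=(m-1)(1-2\eta')-m\varepsilon,$$
so $\eta'=\frac{m-1-m\varepsilon}{m^2+m-1}$.

As $\varepsilon_0$ varies, $\varepsilon$ covers $[\frac{m-2}{2m+1},1-\frac1m)$. At the left endpoint, $\eta'=\frac1{2m+1}$. Monotonicity in $k$ covers all smaller $\varepsilon$. ∎

## 8. An open problem

For small $\varepsilon$ we now have $\varepsilon\le\delta_P(\varepsilon)\le\delta_B(\varepsilon)\le\sqrt{2\varepsilon}+3\varepsilon$. I do not know whether redundancy $k^{O(1)}n^{o(1)}$ is achievable.

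## References

- **[A]** N. Alon, The Shannon capacity of a union, *Combinatorica* 18 (1998).
- **[AL]** N. Alon, E. Lubetzky, Privileged users in zero-error transmission over a noisy channel, *Combinatorica* 27 (2007).
- **[AY]** H. Asi, E. Yaakobi, Nearly optimal constructions of PIR and batch codes, arXiv:1701.07206; journal version, *IEEE Trans. Inf. Theory* 65 (2019), 947–964.
- **[BBJK]** Z. Bar-Yossef, Y. Birk, T. S. Jayram, T. Kol, Index coding with side information, *IEEE Trans. Inf. Theory* 57 (2011).
- **[FKS]** M. Fredman, J. Komlós, E. Szemerédi, Storing a sparse table with O(1) worst case access time, *J. ACM* 31 (1984).
- **[FVY]** A. Fazeli, A. Vardy, E. Yaakobi, Codes for distributed PIR with low storage overhead, ISIT 2015.
- **[FW]** P. Frankl, R. M. Wilson, Intersection theorems with geometric consequences, *Combinatorica* 1 (1981).
- **[GKS]** A. Guo, S. Kopparty, M. Sudan, New affine-invariant codes from lifting, ITCS 2013.
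- **[HKLW]** J. Hastings, A. Kanne, R. Li, M. Wootters, Wedge-lifted codes, arXiv:2011.12435.
- **[HL]** H. D. L. Hollmann, U. Luhaäär, Optimal possibly nonlinear 3-PIR codes of small size, arXiv:2208.14552.
- **[HPPV]** L. Holzbaur, R. Polyanskaya, N. Polyanskii, I. Vorobyev, Lifted Reed–Solomon codes with application to batch codes, arXiv:2001.11981.
- **[HPPVY]** L. Holzbaur, R. Polyanskaya, N. Polyanskii, I. Vorobyev, E. Yaakobi, Lifted multiplicity codes, arXiv:2008.04717; see also arXiv:2110.02008.
- **[IKOS]** Y. Ishai, E. Kushilevitz, R. Ostrovsky, A. Sahai, Batch codes and their applications, STOC 2004.
- **[KSY]** S. Kopparty, S. Saraf, S. Yekhanin, High-rate codes with sublinear-time decoding, *J. ACM* 61 (2014).
- **[LC]** S. Lin, D. J. Costello, *Error Control Coding*, 2nd ed., 2004.
- **[LS]** E. Lubetzky, U. Stav, Nonlinear index coding outperforming the linear optimum, *IEEE Trans. Inf. Theory* 55 (2009).
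- **[LW1]** R. Li, M. Wootters, Lifted multiplicity codes and the disjoint repair group property, arXiv:1905.02270.
- **[LW2]** R. Li, M. Wootters, Improved batch code lower bounds, arXiv:2106.02163.
- **[PPV]** R. Polyanskaya, N. Polyanskii, I. Vorobyev, Binary batch codes with improved redundancy, *IEEE Trans. Inf. Theory* 66 (2020).
- **[PV]** N. Polyanskii, I. Vorobyev, Constructions of batch codes via finite geometry, arXiv:1901.06741.
- **[RV]** S. Rao, A. Vardy, Lower bound on the redundancy of PIR codes, arXiv:1605.01869.
- **[W]** M. Wootters, Linear codes with disjoint repair groups, manuscript, 2016.
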